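# Consistent estimation of the basic neighborhood of hidden Markov random fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finite-state Markov random field on $\mathbb Z^d$, $d\ge2$, is observed through an unknown memoryless channel, which may have as few as two output symbols. We prove that for almost every interaction and channel, the observed law has a least hidden representation, namely the true one, and that this representation is unique up to relabeling. From one realization we estimate the number of hidden states and the basic neighborhood strongly consistently, with no prior bound on either. The specification and the channel are estimated at the parametric rate. The results hold for every Gibbs distribution of the hidden field, without mixing, uniqueness or stationarity.

## 1. Introduction

A hidden Markov random field is a Markov field whose values are seen only through independent noise at each site. Since Geman and Geman [11], this has been the standard model for image restoration and segmentation.

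For a field observed without noise, Csiszár and Talata [8] proved that a penalized pseudo-likelihood finds the basic neighborhood eventually almost surely. They need no prior bound on its size, and they allow phase transition and nonstationarity. Ji and Seymour [14] had treated finitely many candidate models. Noisy observations are among the problems left for further research in [8]. Noise generally destroys the Markov property, so the pseudo-likelihood is no longer available. It is not even clear that the observed law determines what one wants to estimate.

Estimation from degraded data within a given model was studied by Younes [21], by Frigessi and Piccioni [10] for the Ising model, and by Comets and Gidas [7]. The last paper proves consistency of maximum likelihood regardless of phase transition, but recovering the parameter in this way presupposes identifiability. Approximations of BIC for choosing the neighborhood and the number of states have been studied numerically [9, 19].

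For hidden Markov *chains*, the identifiability problem goes back to Blackwell and Koopmans [6]. Identifiability outside a null set of parameters was proved by Petrie [18]; see also Allman, Matias and Rhodes [1]. These results cover chains with more hidden states than output symbols. Their proofs use the fact that one hidden variable separates the past from the future. This fails for $d\ge2$, and we know of no published counterpart of Petrie's theorem for random fields.

We prove such a theorem for every number of hidden states, every neighborhood spanning $\mathbb R^d$, and every output alphabet with at least two symbols. For example, one noisy bit per site generically determines a field with a thousand states, its many-body interactions, the channel and the phase. The theorem is stable and uses only a finite window. It therefore gives consistent model selection under the same weak assumptions on the Gibbs distribution as in [8]. It also gives a restoration rule with the guarantee of the universal denoiser of Weissman et al. [20], which requires a known channel of full rank.

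Our approach borrows from the theory of projected entangled pair states. From Pérez-García et al. [17] we take the linear map from the boundary of a region to its bulk. From Molnár et al. [16] we take the idea of recognizing hidden operations as an algebra of observable ones. The resulting operators resemble those used in spectral learning of hidden chains [13]. The uniqueness theorem of [16] does not apply here, since classical models on the square lattice fail its injectivity hypothesis [17]. For the same reason, the genericity theorem of [15] does not apply.

The main new step is a proof that the nondegeneracy conditions we need hold generically. They are algebraic, so we may verify them at a single *complex* parameter. We use the weights of a graph state, for which the conditions reduce to a covering problem modulo $q$. That problem is solved by a geometric construction combined with the character sum method for additive bases of Alon, Linial and Meshulam [2].

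Section 2 states the results. Section 3 treats sampling error, and Section 4 proves genericity. Section 5 reconstructs the hidden field, and Section 6 excludes models that are too small. Section 7 discusses limitations. The Appendix contains the covering lemma and two elementary facts.

## 2. Notation and statement of the main results

Fix $d\ge2$ and a finite output alphabet $B$ with $|B|\ge2$. A *neighborhood* is a nonempty finite set $\Gamma=-\Gamma\subset\mathbb Z^d\setminus\{0\}$. Its convex hull is denoted by $\Pi$. A *model* is a pair $(q,\Gamma)$ with $q\ge2$, and its hidden alphabet is $A=\{1,\dots,q\}$. Primed symbols refer to a second model or parameter. We write $x_D$ for the restriction of a configuration to $D$.

A *clique* is a nonempty set $\kappa$ of sites such that $i-j\in\Gamma$ for all distinct $i,j\in\kappa$. A *parameter* $\theta=(\phi,W)$ consists of translation-invariant weights $\phi_\kappa:A^\kappa\to(0,\infty)$ and a channel $W(b|a)$ from $A$ to $B$. The parameter set $\Theta(q,\Gamma)$ is a finite product of half-lines and simplices, and we give it Lebesgue measure.

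The hidden field $X$ has any Gibbs distribution for $\phi$. That is, for finite $D$ the conditional law of $X_D$ given $X_{D^c}$ is proportional to $\prod_{\kappa\cap D\ne\emptyset}\phi_\kappa$. These are exactly the positive Markov fields of [8] with Markov neighborhood $\Gamma$; see [12, Chapter 2]. The *one-point specification* $Q$ is the conditional law of $X_0$ given all other sites. The *basic neighborhood* is the set of sites on which $Q$ depends.

Given $X$, the observations $Y_i$ are independent with laws $W(\cdot|X_i)$. We say that $\theta$ *generates* the law of $Y$. Under phase transition it may generate many laws.

For parameters with the same $q$, let $\rho(\theta,\theta')$ be the largest difference between corresponding entries of $(Q,W)$ and $(Q',W')$, minimized over relabelings of $A$.

Hidden states can always be split and neighborhoods enlarged, so models must be compared by size. Write $(q,\Gamma)\preceq(q',\Gamma')$ if one of the following holds:

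- $(\log q)\Pi$ is a proper subset of $(\log q')\Pi'$;
- $(\log q)\Pi=(\log q')\Pi'$ and $q<q'$;
- $q=q'$, $\Pi=\Pi'$ and $\Gamma\subseteq\Gamma'$.

The body $(\log q)\Pi$ measures how much information the field can carry across a hyperplane. The relation $\preceq$ is a partial order, it holds whenever $q\le q'$ and $\Gamma\subseteq\Gamma'$, and each model has finitely many predecessors.

**Theorem 2.1.** *Let $\Gamma$ span $\mathbb R^d$. For almost every $\theta\in\Theta(q,\Gamma)$, the basic neighborhood is $\Gamma$ and the following holds. If $\theta'\in\Theta(q',\Gamma')$ is any parameter such that $\theta$ and $\theta'$ generate a common law, then*
$$(q,\Gamma)\preceq(q',\Gamma').$$
*If moreover $q'=q$ and $\Pi'=\Pi$, then after a relabeling $Q'=Q$, $W'=W$, and the two hidden Gibbs distributions coincide.*

*Proof.* By Proposition 4.1, almost every $\theta$ is regular in the sense of Section 4. The assertions then follow from Propositions 5.1 and 6.1. □

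We now define the estimator. Let $\Omega_\ell=[-\ell,\ell]^d\cap\mathbb Z^d$. Let $\mathcal P_\ell(\theta)$ be the convex hull of the finitely many conditional laws of $Y_{\Omega_\ell}$ given $X_{\Omega_\ell^c}$.

The $n$th sample is $Y_{\Lambda_n}$, for a strictly increasing sequence of finite regions $\Lambda_n$. Choose positive integers $\ell_n\to\infty$ and put
$$\bar\Lambda_n=\{i:i+\Omega_{\ell_n}\subseteq\Lambda_n\},\qquad N_n=|\bar\Lambda_n|.$$
We assume that $N_n\ge|\Lambda_n|/2$ for large $n$. For $\ell\le\ell_n$, let $\widehat P_{n,\ell}$ be the empirical distribution of the blocks $Y_{i+\Omega_\ell}$, $i\in\bar\Lambda_n$. Distributions are compared in the maximum norm $\|\cdot\|$.

**Definition 2.1.** The *discrepancy* of a parameter $\theta'$ is
$$\Delta_n(\theta')=\max_{1\le\ell\le\ell_n}\ \ell^{-2d}\min_{P\in\mathcal P_\ell(\theta')}\|\widehat P_{n,\ell}-P\|.$$
Fix a list of all models in which each appears after its predecessors. Let $(\hat q_n,\widehat\Gamma_n)$ be the first model on which $\inf\Delta_n<N_n^{-1/3}$, or the first model of the list if there is none. Let $\hat\theta_n$ minimize $\Delta_n$ on that model to within $1/N_n$.

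**Theorem 2.2.** *Let $\Gamma$ span $\mathbb R^d$. For almost every $\theta\in\Theta(q,\Gamma)$ there are $C,c>0$ and $n_0$ such that, for every Gibbs distribution of $X$, all $n\ge n_0$ and all $t>0$,*
$$\operatorname{Prob}\{(\hat q_n,\widehat\Gamma_n)\ne(q,\Gamma)\}\le Ce^{-cN_n^{1/3}},$$
$$\operatorname{Prob}\{(\hat q_n,\widehat\Gamma_n)=(q,\Gamma),\ \sqrt{N_n}\,\rho(\hat\theta_n,\theta)>t\}\le Ce^{-ct^2}.$$
*In particular, $(\hat q_n,\widehat\Gamma_n)=(q,\Gamma)$ eventually almost surely.*

*Proof.* Let $\theta$ be regular. By Proposition 3.1, $\Delta_n(\theta)<N_n^{-1/3}$ outside an event of probability at most $Ce^{-cN_n^{1/3}}$.

Only finitely many models are listed before $(q,\Gamma)$. For each of them, Proposition 6.1 gives $\ell$ and $\varepsilon>0$ such that, once $\ell_n\ge\ell$,
$$\Delta_n(\theta')\ge\ell^{-2d}\varepsilon-\Delta_n(\theta)$$
throughout that model. This proves the first bound. The bound is summable because $|\Lambda_n|\ge n-1$.

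When the selected model is correct, Proposition 5.1 gives
$$\rho(\hat\theta_n,\theta)\le C\big(\Delta_n(\hat\theta_n)+\Delta_n(\theta)\big)\le C\big(2\Delta_n(\theta)+1/N_n\big).$$
Another application of Proposition 3.1 proves the second bound. □

**Remark.** The exceptional set is contained in a countable union of algebraic hypersurfaces. Theorem 2.2 uses only finitely many of them, so it holds on a dense open set. The same proofs give both theorems within the subfamily of pair interactions.

For a rule $f:B^{\Omega_{\ell_n}}\to A$, let $e_n(f)$ be the fraction of sites $i\in\bar\Lambda_n$ at which $f(Y_{i+\Omega_{\ell_n}})\ne X_i$.

**Corollary 2.1.** *In Theorem 2.2, suppose that $\ell_n^d=o(\log N_n)$. There is a rule $\hat f_n$, computed from $Y_{\Lambda_n}$ alone, such that eventually almost surely, after relabeling its values,*
$$e_n(\hat f_n)\le\min_f e_n(f)+N_n^{-1/2+o(1)}.$$

The proof is at the end of Section 5.

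## 3. The typicality result

**Proposition 3.1.** *For each model there are $C,c>0$ such that, for every parameter $\theta$ and every law generated by it,*
$$\operatorname{Prob}\{\sqrt{N_n}\,\Delta_n(\theta)\ge t\}\le Ce^{-ct^2}.$$

As in [8], we use sieves in the manner of Besag's coding technique [5]. Let $r$ be the radius of $\Gamma$ in the maximum norm.

**Lemma 3.1.** *For $i\in\bar\Lambda_n$, let $f_i$ be a $[0,1]$-valued function of $(X,Y)_{i+\Omega_\ell}$. Put $Z_i=f_i-\mathbb E[f_i\mid X_{(i+\Omega_\ell)^c}]$. Then*
$$\operatorname{Prob}\Big\{\Big|\sum_iZ_i\Big|\ge\varepsilon N_n\Big\}\le2\exp\Big(-\frac{2N_n\varepsilon^2}{(2\ell+r+1)^d}\Big).$$

*Proof.* Split $\bar\Lambda_n$ into its $s=(2\ell+r+1)^d$ residue classes modulo $2\ell+r+1$. No clique meets two blocks whose centers are in the same class. Given $X$ outside the blocks of one class, the corresponding $Z_i$ are therefore independent and centered, and each ranges over an interval of length one. Hölder's inequality and Hoeffding's lemma give
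$$\mathbb E e^{\lambda\sum_i Z_i}\le\prod_{\text{classes}}\Big(\mathbb E e^{s\lambda\sum_{i\in\text{class}}Z_i}\Big)^{1/s}\le e^{s\lambda^2N_n/8}.$$
The exponential Markov inequality completes the proof. □

*Proof of Proposition 3.1.* Let $P_{n,\ell}$ be the average over $i\in\bar\Lambda_n$ of the conditional laws of $Y_{i+\Omega_\ell}$ given $X_{(i+\Omega_\ell)^c}$. It belongs to $\mathcal P_\ell(\theta)$. By Lemma 3.1 and a union bound, the probability in question is at most
$$\sum_{\ell\ge1}2|B|^{(2\ell+1)^d}\exp\big(-2t^2\ell^{3d}/(r+3)^d\big).$$
This is at most $Ce^{-ct^2}$ for large $t$. Enlarging $C$ covers the remaining $t$. □

## 4. The genericity result

From now on $\Gamma$ spans $\mathbb R^d$. For a finite region $D$, put
$$D^\circ=\{i\in D:i+\Gamma\subseteq D\},\qquad\partial D=D\setminus D^\circ,\qquad D^+=(D+\Gamma)\setminus D.$$
Call $D$ *convex* if it contains every lattice point of its convex hull. For convex $D$, the sets $D^\circ$ and $\partial D$ depend on $\Gamma$ only through $\Pi$.

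Let $R_m=m\Pi\cap\mathbb Z^d$, so that $R_m^\circ=R_{m-1}$. Fix $L=L(q,\Pi)$ as in Lemma A.2, and call the translates of $R_L$ *tiles*. Given a site $j$ and a vector $\lambda\ne0$, choose a vertex $v$ of $\Pi$ maximizing $\langle\lambda,v\rangle$. The tile $S=S(j,\lambda)=j+Lv+R_L$ satisfies
$$j\in\partial S,\qquad\langle\lambda,i-j\rangle\ge0\ \ (i\in S),\qquad\langle\lambda,i-j\rangle>0\ \ (i\in S^\circ).\tag{4.1}$$
Put $R=S(0,e_1)$ and $D_*=R_{4L}$.

Let $F_D=\prod_{\kappa\subseteq D}\phi_\kappa$, and let $\mathcal U_D$ be the space of functions on $A^D$ of the form $f(x_{\partial D})F_D(x)$. The channel acts on functions $u$ on $A^D$ by
$$(W_Du)(y)=\sum_xu(x)\prod_{i\in D}W(y_i|x_i).$$
Define the matrix $M_D$ by $M_Df=W_D(fF_D)$. Its columns are indexed by $A^{\partial D}$, and we denote its range by $V_D$.

A clique meeting both $D$ and $D^c$ lies in $\partial D\cup D^+$. The product of the weights of all such cliques is thus a matrix $H_D(\xi,\eta)$, with $\xi\in A^{\partial D}$ and $\eta\in A^{D^+}$. The conditional laws of $Y_D$ given $X_{D^c}$ are the normalized columns of $M_DH_D$.

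An operator on the coordinates in a subregion is always extended by the identity on the other coordinates. For $S\subseteq D$, write $V_S^D=V_S\otimes\mathbb R^{B^{D\setminus S}}$. Call a function $u$ on $A^D$ *Markov on $S$* if $u/F_S$ does not depend on $x_{S^\circ}$. In that case $W_Du\in V_S^D$. Every element of $\mathcal U_D$ is Markov on every $S\subseteq D$.

Suppose that $M_S$ is injective and $j\in\partial S$. Define
$$O_a^{S,j}=M_S\operatorname{diag}\big(\mathbf 1\{\xi_j=a\}\big)M_S^\dagger,\qquad a\in A,$$
where $\dagger$ denotes the Moore–Penrose inverse. These are $q$ nonzero idempotents whose pairwise products vanish. By construction,
$$O_a^{S,j}W_Du=W_D\big(\mathbf 1\{x_j=a\}u\big)\qquad\text{if $u$ is Markov on $S$}.\tag{4.2}$$
Thus they read a hidden symbol by acting on the observed law. We abbreviate $O_a=O_a^{R,0}$.

To recognize these operators without knowing $\theta$, define
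$$\mathcal A=\{O\in\operatorname{End}(V_R):\ OV_{D_*}\subseteq V_S^{D_*}\text{ for all tiles }S\subseteq D_*\text{ with }0\notin S^\circ\}.$$
Multiplication by $\mathbf 1\{x_0=a\}$ preserves the Markov property on each such $S$. Hence, by (4.2),
$$O_1,\dots,O_q\in\mathcal A\qquad\text{whenever $M_R$ is injective}.\tag{4.3}$$

Call $\theta$ *regular* if the following hold:

- (R1) $M_{R_m}$ is injective for every $m\ge L$.
- (R2) $H_D$ has linearly independent rows for every convex $D$.
- (R3) $\dim\mathcal A=q$.
- (R4) $Q$ depends on $x_v$ for every $v\in\Gamma$.

**Proposition 4.1.** *Almost every $\theta\in\Theta(q,\Gamma)$ is regular.*

The matrices $M_D,H_D$ and the space $\mathcal A$ also make sense over $\mathbb C$, for nonzero complex weights and complex $W$ with $\sum_bW(b|a)=1$. We test the conditions at one such parameter.

Identify $A$ with $\mathbb Z_q$ and let $\omega=e^{2\pi\sqrt{-1}/q}$. Let $\Sigma=-\Sigma\subseteq\Gamma$ be the vertex set of $\Pi$. Choose linearly independent $w_0,w_1\in\mathbb R^B$ with coordinate sums $1$ and $0$, respectively. Define $\theta_*$ by
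$$\phi_{\{i,i+v\}}=\omega^{x_ix_{i+v}}\quad(v\in\Sigma),\qquad W(\cdot|a)=w_0+\omega^aw_1,$$
with all other weights equal to $1$.

We extend $\mathbb Z_q$-valued configurations by zero, and put
$$(Kh)(i)=\sum_{v\in\Sigma}h(i+v),\qquad k_i=K\delta_i,\qquad\mathcal K_D=K\mathbb Z_q^{D^\circ}\subseteq\mathbb Z_q^D.$$
Thus $k_i$ is the indicator of $i+\Sigma$.

**Lemma 4.1.** *Conditions (R1) and (R2) hold at $\theta_*$.*

*Proof.* Write $\hat u(z)=\sum_xu(x)\omega^{\langle z,x\rangle}$. At $\theta_*$,
$$W_Du=\sum_{y\in\{0,1\}^D}\hat u(y)\bigotimes_{i\in D}w_{y_i}.\tag{4.4}$$
For $i\in D^\circ$, define $(T_iu)(x)=\omega^{-\langle k_i,x\rangle}u(x+\delta_i)$. Since $F_D(x+\delta_i)=\omega^{\langle k_i,x\rangle}F_D(x)$, the common fixed space of these operators is $\mathcal U_D$. Also,
$$\widehat{T_iu}(z)=\omega^{-z_i}\hat u(z-k_i).\tag{4.5}$$
Consequently, for $u\in\mathcal U_D$, the modulus $|\hat u|$ is constant on each coset of $\mathcal K_D$.

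If $D=R_m$ with $m\ge L$, every coset meets $\{0,1\}^D$ by Lemma A.2. So $W_Du=0$ forces $\hat u=0$, which proves (R1).

Next, $H_D(\xi,\eta)=\omega^{\langle K\xi,\eta\rangle}$. If $\xi$ is supported in $\partial D$ and $K\xi$ vanishes on $D^+$, then $K\xi$ is supported in $D$. Lemma A.1 gives $\xi=0$. The rows of $H_D$ are therefore distinct characters of $\mathbb Z_q^{D^+}$, which proves (R2). □

**Lemma 4.2.** *At $\theta_*$ we have $\dim\mathcal A\le q$.*

*Proof.* Write $D=D_*$. Let $O\in\mathcal A$. By Lemma 4.1 there is a unique operator $\widetilde O$ on $\mathcal U_R$ with $OW_R=W_R\widetilde O$.

For a function $u$ on $A^D$ and $z\in\mathbb Z_q^{D\setminus R}$, let $u^z$ be its partial Fourier transform at $z$ in the variables outside $R$. If $u\in\mathcal U_D$, then $u^z\in\mathcal U_R$. We first show that
$$\{u^0:u\in\mathcal U_D\}=\mathcal U_R.\tag{4.6}$$
By (4.5), $\mathcal U_D$ splits into subspaces whose Fourier transforms are supported on single cosets of $\mathcal K_D$, and each has dimension at most one. Since $K$ is injective by Lemma A.1, there are $q^{|\partial D|}=\dim\mathcal U_D$ cosets. Hence each coset carries a transform that vanishes nowhere on it. The same is true for $R$. Lemma A.1 also gives $\mathcal K_D\cap\mathbb Z_q^R=\mathcal K_R$. Restricting the transforms to $\mathbb Z_q^R$ now proves (4.6).

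For $i\in R\cup R^+$, define on functions on $A^R$
$$(T_i^Rg)(x)=\omega^{-\langle k_i|_R,x\rangle}g(x+\delta_i|_R).$$
This operator preserves $\mathcal U_R$. On $g=f(\xi)F_R$, it shifts the argument $\xi_i$ of $f$ when $i\in\partial R$. It multiplies $f$ by $\omega^{-(K\xi)(i)}$ when $i\in R^+$.

We claim that $\widetilde O$ commutes with $T_i^R$ for every $i\ne0$. Choose a vertex $v$ maximizing $\langle i,v\rangle$, and put $S=i+(L-1)v+R_L$. Then $i\in S^\circ$ and $0\notin S^\circ$. Moreover $S\subseteq D$, because $i\in R_{2L+1}$.

Let $u\in\mathcal U_D$ and $u'=\widetilde Ou$. By the definition of $\mathcal A$, we have $W_Du'\in V_S^D$. By (4.4) and (4.5), applied on $S$,
$$\hat u'(y)=\omega^{-y_i}\hat u'(y-k_i)\qquad\text{whenever }y\in\{0,1\}^D\text{ equals $1$ on }i+\Sigma.\tag{4.7}$$
Put $k=k_i|_{D\setminus R}$. Every function $g$ on $A^D$ satisfies $(T_ig)^k=T_i^Rg^0$. Using $T_iu=u$, we obtain
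$$(T_iu'-u')^k=(T_i^R\widetilde O-\widetilde OT_i^R)u^0.$$
The right side belongs to $\mathcal U_R$. By (4.7), its Fourier transform vanishes at every $y\in\{0,1\}^R$ that equals $1$ on $(i+\Sigma)\cap R$. By Lemma A.2 these $y$ meet every coset of $\mathcal K_R$, so the right side is zero. Together with (4.6), this proves the claim.

The proof of (R2) showed that the functions $(K\xi)(i)$, $i\in R^+$, separate the points of $A^{\partial R}$. Therefore $\widetilde O$ is multiplication by a function of $\xi$. It commutes with the shifts at all sites of $\partial R\setminus\{0\}$, so this function depends only on $\xi_0$. □

*Proof of Proposition 4.1.* The entries of $M_D$ and $H_D$ are polynomials in the free coordinates of $\theta$. By Lemma 4.1, each instance of (R1) or (R2) is implied by the nonvanishing of a minor that is nonzero at $\theta_*$.

For (R3), summing first over the variables in $R^\circ$ gives $M_{D_*}=(M_R\otimes I)U$, with a polynomial matrix $U$. Consider the homogeneous linear system
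$$(M_RZ\otimes I)U=(M_S\otimes I)Z_S$$
in the unknown matrices $Z$ and $Z_S$, where $S$ runs over the tiles in the definition of $\mathcal A$. Its coefficients are polynomial in $\theta$. When $M_R$ is injective, its solution space is isomorphic to $\mathcal A$. By Lemma 4.2, some minor that is nonzero at $\theta_*$ certifies that the nullity is at most $q$. Where that minor is nonzero and (R1) holds, (4.3) gives (R3).

For each $v\in\Gamma$, independence of $Q$ from $x_v$ is a system of polynomial equations. These fail for a suitable weight on the clique $\{0,v\}$.

There are countably many conditions in all, and the real zero set of a nonzero polynomial is null. □

**Remark.** If $W$ has rank $q$, then (R1) is automatic, and $W_Du\in V_S^D$ holds exactly when $u$ is Markov on $S$. Regularity then depends on $\phi$ alone. So for almost every $\phi$, our theorems hold for *every* channel of rank $q$.

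## 5. The reconstruction

**Proposition 5.1.** *Let $\theta$ be regular. There are $\ell$ and $C$ with the following property. Let $\theta'\in\Theta(q,\Gamma')$ with $\Pi'=\Pi$, let $P\in\mathcal P_\ell(\theta)$ and $P'\in\mathcal P_\ell(\theta')$, and put $\delta=\|P-P'\|$. Then*
$$\rho(\theta,\theta')\le C\delta.$$
*If $\delta<1/C$, then $M_R'$ is injective and, after relabeling, $\|O_a'-O_a\|\le C\delta$ for all $a$. If $\theta$ and $\theta'$ generate a common law, the corresponding joint laws of $(X,Y)$ agree after relabeling.*

No regularity is assumed of $\theta'$. Write $\Omega=\Omega_\ell$. Every $P\in\mathcal P_\ell(\theta)$ equals $W_\Omega\mu$, where $\mu\in\mathcal U_\Omega$ is a mixture of finite-volume Gibbs distributions. For fixed $\theta$ and $\ell$, the entries of $\mu$ are bounded away from zero.

**Lemma 5.1.** *Suppose that $M_R$ is injective. Let $S_1,\dots,S_m\subseteq\Omega$ be tiles, and let $j_s\in\partial S_s$ be sites with $j_s\notin S_t^\circ$ for $s<t$. Then*
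$$O_{a_m}^{S_m,j_m}\cdots O_{a_1}^{S_1,j_1}P=W_\Omega\big(\mathbf 1\{x_{j_1}=a_1,\dots,x_{j_m}=a_m\}\mu\big).$$

*Proof.* After multiplication by the first $t-1$ indicators, $\mu$ is still Markov on $S_t$. Apply (4.2) inductively. □

For $D\subseteq\Omega$, let $P^{(D)}$ be $P$ written as a matrix with rows indexed by $B^D$ and columns by $B^{\Omega\setminus D}$.

**Lemma 5.2.** *For any parameter, the column space of $P^{(D)}$ lies in $V_D$, so its rank is at most $q^{|\partial D|}$. If $\theta$ is regular, $D$ is convex and $\ell$ is large enough, the column space equals $V_D$ for every $P\in\mathcal P_\ell(\theta)$.*

*Proof.* The inclusion holds because $\mu$ is Markov on $D$. This does not require $\Gamma$ to span $\mathbb R^d$.

For the equality, order the sites $j\in D^+$ by increasing Euclidean distance from the convex hull of $D$. Give $j$ the tile $S(j,j-p_j)$, where $p_j$ is the nearest point of the hull. By (4.1), this tile misses $D$, and its interior is strictly farther from the hull than $j$ is. So Lemma 5.1 applies once $\Omega$ contains all these tiles.

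The operators involved act only outside $D$. Applying them and then summing over $y_{\Omega\setminus D}$ gives a linear combination of the columns of $P^{(D)}$. By Lemma 5.1, this combination is
$$\operatorname{Prob}_\mu\{Y_D=\cdot\,,\ X_{D^+}=\eta\},$$
for any prescribed $\eta$. It is a positive multiple of column $\eta$ of $M_DH_D$. By (R2), these columns span $V_D$. □

*Proof of Proposition 5.1.* Choose $\ell$ so that Lemma 5.2 applies to $R$ and $D_*$. Since $\rho\le1$, we may assume that $\delta$ is small. Implied constants depend only on $\theta$.

*Step 1: the spaces.* Let $D$ be $R$ or $D_*$. By (R1) and Lemma 5.2, $P^{(D)}$ has rank $q^{|\partial D|}$. By compactness of $\mathcal P_\ell(\theta)$, its least positive singular value is bounded below. So $P'^{(D)}$ has at least this rank when $\delta$ is small.

Its columns lie in $V_D'$, whose dimension is at most $q^{|\partial D|}$ because $\Pi'=\Pi$. Hence $M_D'$ is injective and $P'^{(D)}$ has column space $V_D'$. By Lemma A.3, the orthogonal projections $\pi_D,\pi_D'$ onto $V_D,V_D'$ differ by $O(\delta)$. By translation invariance, the same holds for every tile.

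*Step 2: the algebra.* Extend operators on $V_R$ by zero on $V_R^\perp$. Then $\mathcal A$ is the kernel of the linear map
$$\Psi(O)=\Big(O-\pi_RO\pi_R,\ \big((I-\pi_S)O\pi_{D_*}\big)_S\Big),$$
with $S$ as in the definition of $\mathcal A$. The corresponding map for $\theta'$ satisfies $\Psi'-\Psi=O(\delta)$. By (R3), $\dim\mathcal A'\le q$ for small $\delta$. By (4.3), $\mathcal A'$ is therefore spanned by $O_1',\dots,O_q'$. By Lemma A.3, the orthogonal projections onto $\mathcal A$ and $\mathcal A'$ differ by $O(\delta)$.

*Step 3: the symbols.* Put $Z=\sum_{a=1}^qaO_a$. There is $Z'=\sum_at_aO_a'$ with $Z'-Z=O(\delta)$. The spectral projection of $Z$ for the disc $|z-a|<1/3$ is $O_a$. Integrating resolvents around this disc shows that the corresponding projection of $Z'$ is $O_a+O(\delta)$, and in particular is nonzero.

Each of these $q$ discs thus contains one of the $q$ numbers $t_b$, and so exactly one. After relabeling, $O_a'=O_a+O(\delta)$.

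*Step 4: the joint law.* Order a finite set $\Phi$ by increasing first coordinate, and give $j\in\Phi$ the tile $j+R$. By (4.1), Lemma 5.1 applies if $\Phi+R\subseteq\Omega$. It expresses the joint law of $(X_\Phi,Y_\Omega)$ through $P$ and translates of the $O_a$. The same formula holds for $\theta'$.

Take $\Phi=R_1$, which contains $\Gamma\cup\Gamma'\cup\{0\}$. The two joint laws differ by $O(\delta)$. Both $Q$ and $W$ are conditional probabilities of this joint law, with denominators bounded away from zero. Hence $\rho(\theta,\theta')=O(\delta)$.

Finally, if the two parameters generate a common law, its marginal on $\Omega$ lies in both $\mathcal P_\ell(\theta)$ and $\mathcal P_\ell(\theta')$. Taking $\delta=0$ gives $O_a'=O_a$. Step 4, with arbitrary $\Phi$ and large $\Omega$, shows that the joint laws agree. □

*Proof of Corollary 2.1.* Write $N=N_n$ and $\widehat P=\widehat P_{n,\ell_n}$, and let $\widehat O_a$ be the operators belonging to $\hat\theta_n$. Define
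$$\hat f_n(y)=\arg\max_a(\widehat O_a\widehat P)(y),$$
with an arbitrary rule if this expression is undefined. Put $\varepsilon=N^{-1/2}\log^2N$. By Theorem 2.2 and Propositions 3.1 and 5.1, eventually almost surely $\widehat O_a=O_a+O(\varepsilon)$ after relabeling.

Let $\widehat J(a,y)$ be the empirical distribution of $(X_i,Y_{i+\Omega_{\ell_n}})$, $i\in\bar\Lambda_n$. It has $N^{o(1)}$ entries. By Lemma 3.1, (4.2) and the Borel–Cantelli lemma, eventually almost surely
$$\|\widehat P-P_{n,\ell_n}\|\le\varepsilon,\qquad\|\widehat J(a,\cdot)-O_aP_{n,\ell_n}\|\le\varepsilon.$$
The operators act on a fixed number of coordinates, so $\|\widehat J(a,\cdot)-\widehat O_a\widehat P\|=O(\varepsilon)$. Since $e_n(f)=1-\sum_y\widehat J(f(y),y)$, the excess error of $\hat f_n$ is at most $N^{o(1)}\varepsilon$. □

## 6. The underestimation

**Proposition 6.1.** *Let $\theta\in\Theta(q,\Gamma)$ be regular, and suppose that $(q,\Gamma)\not\preceq(q',\Gamma')$. There are $\ell$ and $\varepsilon>0$ such that*
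$$\|P-P'\|\ge\varepsilon$$
*for all $\theta'\in\Theta(q',\Gamma')$, $P\in\mathcal P_\ell(\theta)$ and $P'\in\mathcal P_\ell(\theta')$.*

**Lemma 6.1.** *Let $\theta$ be regular and $\Phi\subseteq\partial D$. If each site of $\Phi$ lies in a tile contained in $D$, then $\dim V_D\ge q^{|\Phi|}$.*

*Proof.* If $j\in\Phi$ lies in a tile $S\subseteq D$, then $j\in\partial S$. By (4.2), $O_a^{S,j}$ fixes the columns of $M_D$ with $\xi_j=a$ and annihilates the others. Choose one column for each value of $\xi_\Phi$. These columns are nonzero, and products of the operators isolate each of them. So they are linearly independent. □

*Proof of Proposition 6.1.* Suppose first that $q'=q$ and $\Pi'=\Pi$. Then there is a site $v\in\Gamma\setminus\Gamma'$. By (R4), $Q$ depends on $x_v$, whereas $Q'$ does not. So $\rho(\theta,\theta')$ is bounded away from zero, and Proposition 5.1 applies.

In the other cases it suffices to find a convex $D$ with
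$$\dim V_D>(q')^{|\partial'D|}.\tag{6.1}$$
Indeed, by Lemma 5.2, for large $\ell$ the compact set $\mathcal P_\ell(\theta)$ is then disjoint from the closed set
$$\{P':\operatorname{rank}P'^{(D)}\le(q')^{|\partial'D|}\},$$
which contains every $\mathcal P_\ell(\theta')$.

*Case 1: $(\log q)\Pi\not\subseteq(\log q')\Pi'$.* There is a primitive integer vector $\lambda$ whose maxima $\sigma$ on $\Pi$ and $\sigma'$ on $\Pi'$ satisfy $\sigma\log q>\sigma'\log q'$. Choose lattice coordinates in which $\langle\lambda,\cdot\rangle$ is the first coordinate. In these coordinates, put $g=(L+1)\sigma$ and
$$D=\big([-g,g]\times[-m,m]^{d-1}\big)\cap\mathbb Z^d.$$
Every site with $|j_1|>g-\sigma$ belongs to $\partial D$. Unless it is within a bounded distance of the lateral faces, one of the tiles $S(j,\pm\lambda)$ lies in $D$. Lemma 6.1 gives
$$\log\dim V_D\ge2\sigma(2m+1)^{d-1}\log q-O(m^{d-2}).$$
On the other hand, $|\partial'D|\le2\sigma'(2m+1)^{d-1}+O(m^{d-2})$. So (6.1) holds for large $m$.

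*Case 2: $(\log q)\Pi=(\log q')\Pi'$ and $q'<q$.* The two lattice polytopes are proportional. Hence $\Pi=a\Pi_0$ and $\Pi'=a'\Pi_0$ for a lattice polytope $\Pi_0$ and coprime integers $a<a'$, with $a\log q=a'\log q'$.

By Ehrhart's theorem [4], $p(k)=|k\Pi_0\cap\mathbb Z^d|$ is a polynomial of degree $d\ge2$ with positive leading coefficient. It is therefore strictly convex for large arguments. For $D=R_m$ and large $m$,
$$\frac{|\partial D|}{a}=\frac{p(ma)-p(ma-a)}{a}>\frac{p(ma)-p(ma-a')}{a'}=\frac{|\partial'D|}{a'}.$$
Since $\dim V_D=q^{|\partial D|}$ by (R1), this gives (6.1). □

## 7. Discussion

The Markov property survives noise in a linear form. The conditional laws on a region lie in a space whose dimension is exponential in the boundary of the region, while the ambient dimension is exponential in its volume. These constraints hold in every phase, and generically they determine the hidden field. They play the role that the one-point conditional probabilities play in [8].

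Some exceptional set is unavoidable: if $X$ is independent across sites, only the one-site law of $Y$ can be observed. Our theorems do not decide identifiability at a prescribed exceptional parameter. Nor do they cover every lower-dimensional family, such as deterministic channels that merge states. It remains open whether every channel of rank at least two is regular for almost every interaction.

The estimator avoids the likelihood of the whole sample. If $\ell_n^d=o(\log\log N_n)$, testing a fixed model amounts to solving a system of polynomial inequalities with $(\log N_n)^{o(1)}$ variables and constraints, of degree $O(\ell_n^d)$. The algorithms of [3] do this in time $N_n^{o(1)}$. Counting the blocks then dominates, and model selection takes time $N_n^{1+o(1)}$ eventually almost surely. This is only an asymptotic statement. The windows in our proof are large, the constants may deteriorate near the exceptional set, and a practical procedure will need further work.

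## Appendix

**Lemma A.1.** *The operator $K$ is injective on finitely supported functions $h:\mathbb Z^d\to\mathbb Z_q$. If $Kh$ is supported in a convex region $D$, then $h$ is supported in $D^\circ$.*

*Proof.* Let $h\ne0$. For a dense set of $\lambda$, the functional $\langle\lambda,\cdot\rangle$ has unique maximizers $i$ on $\operatorname{supp}h$ and $v$ on $\Sigma$. Then $(Kh)(i+v)=h(i)\ne0$, which proves injectivity.

Under the second hypothesis, this also gives $i+v\in D$. Comparing support functions shows that $\operatorname{supp}h+\Pi$ lies in the convex hull of $D$. The claim follows because $D$ is convex. □

**Lemma A.2.** *There is $L=L(q,\Pi)\ge1$ with the following property. Let $m\ge L$, and let $E\subseteq R_m$ satisfy $|E|\le|\Sigma|$. Then every coset of $\mathcal K_{R_m}$ in $\mathbb Z_q^{R_m}$ contains a vector $y\in\{0,1\}^{R_m}$ that equals $1$ on $E$.*

*Proof.* The annihilator of $\mathcal K_{R_m}$ is
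$$\mathcal H=\{h\in\mathbb Z_q^{R_m}:Kh=0\text{ on }R_{m-1}\}.$$
For large $m$, we first construct a random set $I\subseteq R_m$ such that
$$h\mapsto h_I\text{ is injective on }\mathcal H,\qquad\operatorname{Prob}\{j\in I\}\le C/m\quad(j\in R_m).\tag{A.1}$$

Write $\Pi=\{s:\langle\nu,s\rangle\le1\text{ for all }\nu\}$, with one normal $\nu$ for each facet. If some facets have empty intersection, then the minimum of their functionals is bounded away from $1$ on $\Pi$, by compactness. So there is $\tau\in(0,1)$ such that, for each $s\in\Pi$, the facets with $\langle\nu,s\rangle>\tau$ have a common vertex.

Let $\gamma$ be the least positive value of $1-\langle\nu,v\rangle$ over normals $\nu$ and vertices $v$. Let $\zeta$ be uniform on a ball about the origin, so small that $|\langle\zeta,v-v'\rangle|<\gamma(1-\tau)/2$ for all $v,v'\in\Sigma$. Define
$$G(s)=\tfrac12\sum_\nu\big(\langle\nu,s\rangle-\tau\big)_+^2+\langle\zeta,s\rangle.$$

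Fix $j\in R_m$ and put $s=j/m$. Let $v\in\Sigma$ maximize $\langle\nabla G(s),v\rangle$. We claim that
$$j-v\in R_{m-1}.\tag{A.2}$$
We must check that $\langle\nu,j-v\rangle\le m-1$ for each $\nu$. This is clear if $\langle\nu,j\rangle\le m-2$, since $\langle\nu,v\rangle\ge-1$.

Otherwise $\langle\nu,s\rangle-\tau\ge(1-\tau)/2$ for large $m$. Let $v^*$ be a common vertex of the facets contributing to $\nabla G(s)$. If $\langle\nu,v\rangle<1$, then
$$\langle\nabla G(s),v^*-v\rangle\ge\gamma(1-\tau)/2+\langle\zeta,v^*-v\rangle>0,$$
contradicting the choice of $v$. So $\langle\nu,v\rangle=1$, and (A.2) follows.

The gradient of $G$ is Lipschitz. Hence, for a constant $C_1$ and every $v'\in\Sigma$,
$$G\Big(\frac{j-v+v'}m\Big)-G\Big(\frac jm\Big)\le\frac{\langle\nabla G(s),v'-v\rangle}m+\frac{C_1}{m^2}.$$
Put $j$ in $I$ if $|\langle\nabla G(s),v'-v''\rangle|\le C_1/m$ for some distinct $v',v''\in\Sigma$. This confines $\zeta$ to finitely many slabs of width $O(1/m)$, so it has probability at most $C/m$.

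If $j\notin I$ and $h\in\mathcal H$, then by (A.2) the equation $(Kh)(j-v)=0$ holds. It expresses $h(j)$ through values at sites of $R_m$ where $G(\cdot/m)$ is strictly smaller. So if $h\ne0$, a site minimizing $G(\cdot/m)$ on $\operatorname{supp}h$ lies in $I$. This proves (A.1).

Let $|h|$ be the number of nonzero entries of $h$, and put $\beta=\max\{1/2,\cos(\pi/q)\}$. By (A.1), $|h|\ge(m/C)\,\mathbb E|h_I|$. Jensen's inequality and the injectivity in (A.1) give
$$\sum_{0\ne h\in\mathcal H}\beta^{|h|}\le\mathbb E\sum_{0\ne h\in\mathcal H}\beta^{m|h_I|/C}\le\big(1+q\beta^{m/C}\big)^{|R_m|}-1.\tag{A.3}$$
The right side tends to zero, because $|R_m|=O(m^d)$.

Finally, let $y$ equal $1$ on $E$ and have independent uniform $\{0,1\}$ entries elsewhere. For any $z\in\mathbb Z_q^{R_m}$, orthogonality of characters gives
$$|\mathcal H|\operatorname{Prob}\{y-z\in\mathcal K_{R_m}\}=\sum_{h\in\mathcal H}\mathbb E\,\omega^{\langle h,y-z\rangle}\ge1-\beta^{-|\Sigma|}\sum_{0\ne h\in\mathcal H}\beta^{|h|}.$$
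By (A.3) this is positive for all large $m$, uniformly in $z$ and $E$. □

**Lemma A.3.** *Let $Z,Z'$ be matrices of the same size and rank, and let $s$ be the least positive singular value of $Z$. In Euclidean operator norm, the orthogonal projections onto their column spaces differ by at most $\|Z-Z'\|/s$. The same holds for their kernels.*

*Proof.* Orthogonal projections $\pi,\pi'$ of equal rank satisfy $\|\pi-\pi'\|=\|(I-\pi')\pi\|$. For the column spaces,
$$(I-\pi')\pi=(I-\pi')(Z-Z')Z^\dagger,$$
which gives the bound. Transposing gives the statement for kernels. □

## References

[1] Allman, E. S., Matias, C. and Rhodes, J. A. (2009). Identifiability of parameters in latent structure models with many observed variables. *Ann. Statist.* **37** 3099–3132.

[2] Alon, N., Linial, N. and Meshulam, R. (1991). Additive bases of vector spaces over prime fields. *J. Combin. Theory Ser. A* **57** 203–210.

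[3] Basu, S., Pollack, R. and Roy, M.-F. (2006). *Algorithms in Real Algebraic Geometry*, 2nd ed. Springer, Berlin.

[4] Beck, M. and Robins, S. (2007). *Computing the Continuous Discretely*. Springer, New York.

[5] Besag, J. (1974). Spatial interaction and the statistical analysis of lattice systems. *J. Roy. Statist. Soc. Ser. B* **36** 192–236.

[6] Blackwell, D. and Koopmans, L. (1957). On the identifiability problem for functions of finite Markov chains. *Ann. Math. Statist.* **28** 1011–1015.

[7] Comets, F. and Gidas, B. (1992). Parameter estimation for Gibbs distributions from partially observed data. *Ann. Appl. Probab.* **2** 142–170.

[8] Csiszár, I. and Talata, Zs. (2006). Consistent estimation of the basic neighborhood of Markov random fields. *Ann. Statist.* **34** 123–145.

[9] Forbes, F. and Peyrard, N. (2003). Hidden Markov random field model selection criteria based on mean field-like approximations. *IEEE Trans. Pattern Anal. Mach. Intell.* **25** 1089–1101.

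[10] Frigessi, A. and Piccioni, M. (1990). Parameter estimation for two-dimensional Ising fields corrupted by noise. *Stochastic Process. Appl.* **34** 297–311.

[11] Geman, S. and Geman, D. (1984). Stochastic relaxation, Gibbs distributions, and the Bayesian restoration of images. *IEEE Trans. Pattern Anal. Mach. Intell.* **6** 721–741.

[12] Georgii, H.-O. (1988). *Gibbs Measures and Phase Transitions*. de Gruyter, Berlin.

[13] Hsu, D., Kakade, S. M. and Zhang, T. (2012). A spectral algorithm for learning hidden Markov models. *J. Comput. System Sci.* **78** 1460–1480.

[14] Ji, C. and Seymour, L. (1996). A consistent model selection procedure for Markov random fields based on penalized pseudolikelihood. *Ann. Appl. Probab.* **6** 423–443.

[15] Jia, Y. and Capel, A. (2023). A generic quantum Wielandt's inequality. arXiv:2301.08241.

[16] Molnár, A., Garre-Rubio, J., Pérez-García, D., Schuch, N. and Cirac, J. I. (2018). Normal projected entangled pair states generating the same state. arXiv:1804.04964.

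[17] Pérez-García, D., Verstraete, F., Cirac, J. I. and Wolf, M. M. (2007). PEPS as unique ground states of local Hamiltonians. arXiv:0707.2260.

[18] Petrie, T. (1969). Probabilistic functions of finite state Markov chains. *Ann. Math. Statist.* **40** 97–115.

[19] Stoehr, J., Marin, J.-M. and Pudlo, P. (2016). Hidden Gibbs random fields model selection using Block Likelihood Information Criterion. arXiv:1602.02606.

[20] Weissman, T., Ordentlich, E., Seroussi, G., Verdú, S. and Weinberger, M. J. (2005). Universal discrete denoising: Known channel. *IEEE Trans. Inform. Theory* **51** 5–28.

[21] Younes, L. (1989). Parametric inference for imperfectly observed Gibbsian fields. *Probab. Theory Related Fields* **82** 625–645.
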